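# A Conformally Invariant Random Field with Values in $G/U$, and its Diagonal Distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the complexification of a simply connected compact simple Lie group $U$. We construct the $G/U$ Wess–Zumino–Witten model, on simply connected domains and on the sphere, as a conformally invariant Markov random field. Its correlation functions satisfy the Knizhnik–Zamolodchikov equations, and on the sphere its diagonal part is a Gaussian free field. At the level of Karabali and Nair, its distribution on a circle is given by Pickrell's invariant measure for the loop group. The field is grown along a Loewner chain, and the flatness of the Knizhnik–Zamolodchikov connection makes the result independent of the chain.

## §0. Introduction.

Let $U$ be a simply connected compact Lie group with simple Lie algebra, and let $G$ be its complexification. Harish-Chandra's formula
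$$\int_U a^{-i\lambda}=\prod_{\alpha>0}\frac{\langle 2\delta,\alpha\rangle}{\langle 2\delta-i\lambda,\alpha\rangle}\tag{0.1}$$
gives the distribution of the positive diagonal factor $a$ of a random element of $U$. In [Pi1] Pickrell extended (0.1) to compact symmetric spaces, by transferring the integral to the noncompact dual, a submanifold of $G/U$.

His motivation came from loop spaces. A completion of the loop group of $G$ carries a probability measure $\mu$ which is biinvariant under polynomial loops in $U$ ([Pi2], [Pi3]). In [Pi4] he proposes that such measures should be fixed time distributions of two dimensional Feynman measures. He also singles out, as the two dimensional counterpart of $\mu$, a finite measure whose existence was asserted by Karabali and Nair [KN].

The latter is the case $k=2\check h$ of the formal expression
$$e^{-kS(H)}\prod_z dH(z).\tag{0.2}$$
Here $\check h$ is the dual Coxeter number, $H$ maps a Riemann surface to $\{g^*g:g\in G\}\simeq G/U$, and $S$ is the Wess–Zumino–Witten action. This model goes back to Gawędzki and Kupiainen [GK]. For $U=SU(2)$ it was constructed by Guillarmou, Kupiainen and Rhodes [GKR]. To my knowledge no construction has been given for any other simple group (see the introduction to [B]).

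We give a construction, in genus zero, for every $U$. It is guided by a heuristic consequence of the Polyakov–Wiegmann identity. Given the field outside a simply connected domain, the field inside should be $\Phi^*H'\Phi$, where $\Phi$ is holomorphic and $H'$ is an independent field with boundary value $1$. We construct the laws of the functions $\Phi$, and then recover the field.

A *disk* will mean a domain in $\hat{\mathbb C}$ which is conformally equivalent to the unit disk $\Delta$. An open set $V$ is *admissible* if all its components are disks. We write $\mathrm{Hol}(V)$ for the group of holomorphic maps $V\to G$, and $U^V$ for the subgroup of locally constant maps into $U$. The conformal radius at $z$ of the component of $V$ containing $z$ is $r_V(z)$. For real $k>\check h$ put
$$\kappa=\check h/(k-\check h),\qquad c(\lambda)=\langle\lambda,\lambda+2\delta\rangle .$$

**(0.3) Theorem.** *For each $\kappa>0$ there are probability measures $\nu_{V,V'}$ on $\mathrm{Hol}(V')$, indexed by admissible sets $V'\subset V$, with the following properties.*

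*(a) They are conformally invariant, they are products over the components of $V$, and they satisfy the sewing rule $\nu_{V,V''}=\nu_{V',V''}*\nu_{V,V'}$.*

*(b) In a disk, the correlation functions exist for all complex weights $\lambda$. They have conformal dimensions $-\kappa c(\lambda)$ and satisfy the Knizhnik–Zamolodchikov equations of level $-k$.*

*(c) Let $\pi$ be the irreducible representation with highest weight $\lambda$, where $\kappa\langle\lambda,\lambda\rangle<1/2$. When $V$ cuts a disk $D$ into smaller and smaller pieces, and $\Phi$ has law $\nu_{D,V}$, the matrix valued measure $r_V^{2\kappa c(\lambda)}\pi(\Phi^*\Phi)\,d^2z$ converges in law. The limit is nonzero, conformally covariant, and has the Markov property described above.*

*(d) If $k\ge2\check h$, there are Möbius invariant probability measures $\nu_{\hat{\mathbb C},V}$ on $\mathrm{Hol}(V)/G$ which are compatible with sewing. The diagonal part of the corresponding field is a Gaussian free field.*

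*(e) If $k=2\check h$, then $\nu_{\hat{\mathbb C},\Delta}$ is the law of the left Riemann–Hilbert factor of a $\mu$-distributed loop.*

When $k\ge2\check h$, part (c) applies to the defining representation of $SU(2)$, and to the adjoint representation of every other group. Properties (a)–(e) are the sense in which we realize (0.2). We do not prove that a lattice version of (0.2) converges, and we do not compare our field with that of [GKR] beyond these properties.

The measures are defined by a stochastic differential equation along a Loewner chain. In the abelian case this is the construction of the free field from Hadamard's formula, due to Hedenmalm and Nieminen [HN]. Equations of a similar form, coupled to SLE and related to the Knizhnik–Zamolodchikov equations, were introduced for the compact model in [BGLW] and [ABI]. Exchanging two growth processes in small steps is familiar from [D], and (c) is a matrix form of Kahane's multiplicative chaos [Kah]. On the circle, measures corresponding to $k>2\check h$ were constructed by Baverez [B]. The new point is that, with noise in the noncompact directions, the law of the solution depends only on the endpoints of the chain.

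This independence is proved in §1. In §2 we pass to disconnected sets and obtain (a). Parts (b) and (c) are proved in §3, and (d) in §4. The appendix contains the proof of (e).

**Notation.** We realize $G$ as a group of matrices in which $U$ is unitary. The form $\langle\cdot,\cdot\rangle$ is the Killing form, $\{t_a\}$ is an orthonormal basis of $i\mathfrak u$, and $\delta$ is half the sum of the positive roots. The highest root $\vartheta$ satisfies $c(\vartheta)=1$ and $\langle\vartheta,\vartheta\rangle=1/\check h$. The Iwasawa decomposition is written $g\in U\mathbf a(g)N^+$, with $\mathbf a(g)\in\exp(\mathfrak h_{\mathbb R})$. The convolution $\nu'*\nu$ is the law of $\Phi'\Phi$, on the smaller of the two domains, for independent $\Phi'\sim\nu'$ and $\Phi\sim\nu$.

## §1. Loewner Chains and the Knizhnik–Zamolodchikov Connection.

A *chain* of length $T$ with basepoint $o$ is a decreasing family of disks $D_t\ni o$, $0\le t\le T$, with $r_{D_t}(o)=e^{-t}r_{D_0}(o)$. Let $f_t:D_t\to\Delta$ be the Riemann map with $f_t(o)=0$ and $f_t'(o)>0$. By the Loewner–Kufarev theorem (§6.1 of [Po]), $f_t(z)$ is Lipschitz in $t$ for $z\in D_T$, and there is a measurable family of probability measures $\rho_t$ on $S^1$ such that
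$$\partial_tf_t=f_t\int S(f_t,\zeta)\,\rho_t(d\zeta),\qquad S(w,\zeta)=\frac{\zeta+w}{\zeta-w}.\tag{1.1}$$

Any two disks $D\supset D'\ni o$ are joined by a chain. If $D'$ is a Jordan domain with closure in $D$, use the level curves of the annulus between them. The general case follows by exhausting $D'$ and applying the Arzelà–Ascoli theorem.

Let $W=\sum W^at_a$, where the $W^a$ are independent real white noises on $[0,T]\times S^1$ with intensity $\kappa\,dt\,\rho_t(d\zeta)$. For $z\in D_T$ consider the Stratonovich equation
$$d\Phi_t(z)=\Big(\int S(f_t(z),\zeta)\circ W(dt,d\zeta)\Big)\Phi_t(z),\qquad\Phi_0=1.\tag{1.2}$$
In Itô form this is a linear equation with deterministic coefficients, holomorphic in $z$. Since $|f_t|\le|f_T|$, the coefficients are bounded on $\{|f_T|\le r\}$ in terms of $r<1$ alone. Picard iteration and the submean value inequality give a solution $\Phi_t\in\mathrm{Hol}(D_T)$. All its moments on $\{|f_T|\le r\}$ are bounded in terms of $r$ and $T$, and
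$$\mathbb E\sup_{|f_T(z)|\le r}\|\Phi_T(z)-1\|^2\le C_rT,\qquad T\le1.\tag{1.3}$$

The *law of the chain* is the law of $u\Phi_T$, where $u\in U$ is independent and Haar distributed. The noise is $Ad(U)$-invariant. Hence this law is $U$-biinvariant, and concatenation of chains corresponds to convolution.

**(1.4) Theorem.** *The law of a chain depends only on $D=D_0$ and $D'=D_T$.*

We denote this law by $\nu_{D,D'}$. It is conformally invariant by construction. To prove (1.4) we first identify the generator of (1.2).

Fix distinct points $z_1,\dots,z_n\in D'$. Let $T^i_a$ be the holomorphic vector field on $G^n$ generated by left multiplication by $t_a$ in the $i$th factor, and put $T^{i^*}_a=-\overline{T^i_a}$. The indices $I,J$ will run over $1,\dots,n,1^*,\dots,n^*$. The $T^I$ form $2n$ commuting copies of $\mathfrak g$, with the same structure constants. Set
$$\Omega_{IJ}=\Omega_{JI}=\sum_aT^I_aT^J_a.$$

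Let $\mathcal F$ be the space of smooth functions $F$ on $G^n$ which are invariant under simultaneous left translation by $U$, and for which, for some $p\ge 0$, all the norms
$$|F|_m=\max_X\sup_g|XF(g)|\prod\|g_i\|^{-p}$$
are finite. Here $X$ runs over the monomials of degree at most $m$ in the $T^I_a$. The invariance says that $\sum_IT^I_aF=0$. So the $\Omega_{IJ}$ preserve $\mathcal F$, and for any scalars $b_I$,
$$\sum_{I,J}(b_I+b_J)\,\Omega_{IJ}=0\quad\text{on }\mathcal F.\tag{1.5}$$

Put $S_i=S(f_t(z_i),\zeta)$ and $S_{i^*}=-\overline{S_i}$. The process $(\Phi_t(z_i))$ has generator
$$L_t=\frac\kappa2\sum_{I,J}\Big(\int S_IS_J\,d\rho_t\Big)\Omega_{IJ}.\tag{1.6}$$
Let $P_tF(g)=\mathbb E\,F(\Phi_t(z_1)g_1,\dots,\Phi_t(z_n)g_n)$, and call $P=P_T$ the operator of the chain. Differentiating $P_tF$ only produces factors $Ad\,\Phi_t(z_i)$, so $|P_tF|_m\le C|F|_m$. Itô's formula gives $P_t=1+\int_0^tP_sL_s\,ds$. Iterating,
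$$P=1+\int L_t\,dt+\iint_{s<t}L_sL_t\,ds\,dt+O(T^3).\tag{1.7}$$
Here $O(T^j)$ denotes an operator $R$ with $|RF|_m\le CT^j|F|_{m+2j}$. The constants are uniform over all chains with basepoint $o$ which lie between $D$ and $D'$.

Let $M$ be the manifold of tuples $(w_i,w_i')$, where the $w_i\in\Delta$ are distinct and $w_i'\in\mathbb C^\times$. A Riemann map $f$ determines the point $(f(z_i),f'(z_i))\in M$. Define multivalued functions on $M$ by
$$\ell_{ij}=\log(w_i-w_j)\ \ (i\ne j),\qquad\ell_{ii}=\log w_i',$$
$$\ell_{i^*j^*}=\overline{\ell_{ij}},\qquad\ell_{ij^*}=\ell_{j^*i}=\log(1-w_i\bar w_j),$$
and consider the closed one-form
$$\omega=\kappa\sum_{I,J}\Omega_{IJ}\,d\ell_{IJ},$$
with values in operators on $\mathcal F$.

**(1.8) Lemma.** *(a) Along a chain, $L_t\,dt=\omega$.*

*(b) The pullback of $\omega$ along a path $f_t$ does not change if $f_t$ is replaced by $m_t\circ f_t$, with $m_t\in Aut(\Delta)$.*

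*(c) $\omega\wedge\omega=0$.*

*Proof of (1.8).* Substituting $w=\zeta(S-1)/(S+1)$ gives
$$\frac{w_iS_i-w_jS_j}{w_i-w_j}=\frac{S_iS_j+S_i+S_j-1}2,$$
$$-\frac{w_i\bar w_j(S_i+\overline{S_j})}{1-w_i\bar w_j}=\frac{S_iS_{j^*}+S_i-S_{j^*}-1}2.$$
By (1.1), therefore,
$$2\dot\ell_{IJ}=\int(S_IS_J+b_I+b_J)\,d\rho_t,\qquad b_i=S_i-\tfrac12,\quad b_{i^*}=\overline{b_i}.$$
The case $I=J$ is the limiting case of the first identity. Now (a) follows from (1.5) and (1.6).

For $m\in Aut(\Delta)$ we have
$$\frac{m(v)-m(w)}{v-w}=\sqrt{m'(v)m'(w)},\qquad\frac{1-m(v)\overline{m(w)}}{1-v\bar w}=\sqrt{m'(v)\overline{m'(w)}}.$$
Thus $\ell_{IJ}$ changes by a term of the form $b_I+b_J$, and (1.5) gives (b).

For (c) we may assume that all $w_i\neq0$. Put $w_{i^*}=1/\bar w_i$. By (1.5), $\omega$ equals
$$\kappa\sum_{I\ne J}\Omega_{IJ}\,d\log(w_I-w_J)$$
plus multiples of the Casimir operators $\Omega_{II}$, which commute with all the $\Omega_{JK}$. This is the Knizhnik–Zamolodchikov form in $2n$ variables, whose exterior square vanishes ([KZ]; see chapter XIX of [Kas]). ∎

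*Proof of (1.4).* First fix the basepoint. The disks between $D$ and $D'$ determine a relatively compact subset of $M$, by the monotonicity of the hyperbolic metric. Chains move in this subset with bounded speed.

Suppose two such chains have the same endpoints and small length $\le2\epsilon$. Their paths lie in a ball of $M$, on which $\omega=dA$, with $A$ vanishing at the initial point. The two integrals in (1.7) are $\int dA$ and $\int A\,dA$. Both depend only on the endpoints, because $d(A\,dA)=\omega\wedge\omega=0$. Hence the operators of the two chains satisfy
$$P-P'=O(\epsilon^3).\tag{1.9}$$

Now let $D^1_t$ and $D^2_t$ be arbitrary chains from $D$ to $D'$. Put $\epsilon=T/q$. For $0\le j,l\le q$ let $D_{j,l}$ be the component of $D^1_{j\epsilon}\cap D^2_{l\epsilon}$ which contains $D'$. It is a disk.

If $B'\subset B$ and $E$ are domains containing $o$, the Green functions with pole $o$ satisfy
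$$\mathcal G_{B\cap E}-\mathcal G_{B'\cap E}\le\mathcal G_B-\mathcal G_{B'}.$$
Indeed, the right side is the occupation density of Brownian motion between its exits from $B'$ and from $B$. The left side counts only those times which also precede its exit from $E$. Evaluating at the pole, we see that $\log r_{D_{j,l}}(o)$ decreases by at most $\epsilon$ when $j$ or $l$ increases by one.

Choose a chain for each edge of the grid, using the given chains on the two axes. Each of these has length at most $\epsilon$. The edges with $j=q$ or $l=q$ have length zero, since there $D_{j,l}=D'$. So the two monotone paths around the boundary of the grid are the given chains.

One of these paths is carried to the other by $q^2$ moves, each across a single square. By (1.9), and the uniform bounds for the operators which precede and follow the square, a move changes $PF(1)$ by at most $C\epsilon^3|F|_6$. Since $q^2\epsilon^3\to0$, the two chains give the same value of $PF(1)$. As $F$ and the $z_i$ are arbitrary, they have the same law.

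Finally, keep the disks $D_t$ and move the basepoint to $o'\in D'$. The formulas for $\dot\ell_{IJ}$ give
$$\partial_t\log r_{D_t}(o')=-\int\big(\mathrm{Re}\,S(f_t(o'),\zeta)\big)^2\rho_t(d\zeta),$$
so the change of time is bi-Lipschitz. By (a) and (b) of (1.8), $L_t\,dt$ is unchanged. Applying (1.7) on the intervals of a fine partition shows that $P$ is unchanged. ∎

We write $P_{D,D'}$ for the operator of any chain from $D$ to $D'$.

When $n=1$, we have $\Omega_{11}=\Omega_{1^*1^*}=-\Omega_{11^*}$ on $\mathcal F$. Call $\varphi\in\mathcal F$ an *eigenfunction* with eigenvalue $c$ if $\Omega_{11}\varphi=c\varphi$. The function $\mathbf a^{2\lambda}$, for any $\lambda\in\mathfrak h^*$, is an eigenfunction with eigenvalue $c(\lambda)$. So are the entries of $\pi(g^*g)$, if $\pi$ is irreducible with highest weight $\lambda$.

**(1.10) Corollary.** *(a) If $\varphi$ is an eigenfunction with eigenvalue $c$, then*
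$$\int\varphi(\Phi(z)g)\,d\nu_{D,D'}=\big(r_D(z)/r_{D'}(z)\big)^{2\kappa c}\varphi(g).$$

*(b) Suppose that the Riemann maps $f_s:D_s\to\Delta$ extend univalently to a fixed neighborhood of $\overline{D_0}$ and depend smoothly on $s$. The $D_s$ need not be nested. If $\overline{D'}\subset D_0$, then at $s=0$*
$$\partial_sP_{D_s,D'}F=-\omega(\partial_s)P_{D_s,D'}F.$$

*Proof of (1.10).* For (a), take $z$ as basepoint. Then $L_t=2\kappa\Omega_{11}$.

For (b), we may normalize the $f_s$ at a point of $D'$, by (b) of (1.8). For a large constant $C$, the disk $D''=\{|f_0|<1-C|s|\}$ lies in $D_0\cap D_s$. By (1.7), and because $\omega$ is closed,
$$P_{D_s,D''}-P_{D_0,D''}=-\int_0^s\omega+O(s^2).$$
Apply this to $P_{D'',D'}F$, which equals $P_{D_0,D'}F+O(s)$ in every norm. ∎

## §2. Sewing.

**(2.1) Theorem.** *The measures $\nu_{D,D'}$ extend uniquely to a family $\nu_{V,V'}$, indexed by admissible sets $V'\subset V$, such that*

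*(i) $\nu_{V,V'}$ is left $U^{V'}$-invariant and right $U^V$-invariant;*

*(ii) $\nu_{V,V'}$ is the product of the $\nu_{D,D\cap V'}$ over the components $D$ of $V$;*

*(iii) $\nu_{V,V''}=\nu_{V',V''}*\nu_{V,V'}$.*

*This family is conformally invariant.*

By (ii) it suffices to define $\nu_{D,V}$ when $D$ is a disk. We will join the components of $V$ by thin corridors, and show that the position of the corridors does not matter.

Let $d$ be a Riemannian distance on $G$ which is left $U$-invariant and right $G$-invariant. For a compact set $A$, let $d_A$ be the complete metric on laws of continuous maps $A\to G$ given by the infimum, over all couplings, of $\mathbb E\min(1,\sup_Ad(\Phi,\Phi'))$. If $\Phi\sim\nu$ is defined on a set containing $V$, let $[\nu]_V$ be the law of $u\,\Phi|_V$, where $u\in U^V$ is independent and Haar distributed.

Call $V$ *regular* if it is a finite union of smooth Jordan domains $V_j$ with disjoint closures. Suppose that $V$ is regular and $\overline V\subset D$. Fix points $o_j\in V_j$, and for a disk $N\supset V$ put
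$$\tau(N)=\max_j\log\big(r_N(o_j)/r_V(o_j)\big).$$

Let $V\subset N'\subset N$, let $b\sim\nu_{N,N'}$, and let $A\subset V$ be compact. By (1.4) we can apply (1.3) with each $o_j$ as basepoint. By the Schwarz lemma, $A\cap V_j$ then lies in a set $\{|f_T|\le r\}$, with $r$ depending only on $A$, $V$ and $o_j$. Therefore
$$\mathbb E\min\Big(1,\inf_{u\in U^V}\sup_Ad(b,u)\Big)\le C\tau(N)^{1/2}.\tag{2.2}$$
If $N\subset D$, then $\nu_{D,N'}=\nu_{N,N'}*\nu_{D,N}$. Since $d$ is right invariant, it follows that
$$d_A\big([\nu_{D,N'}]_V,[\nu_{D,N}]_V\big)\le C\tau(N)^{1/2}.\tag{2.3}$$

**(2.4) Lemma.** *There is a unique law $\nu_{D,V}$ on $\mathrm{Hol}(V)$ such that, for every compact $A\subset V$ and every disk $N$ with $\overline V\subset N\subset D$,*
$$d_A\big(\nu_{D,V},[\nu_{D,N}]_V\big)\le C\tau(N)^{1/2}.$$
*The constant does not depend on $D$ or $N$.*

*Proof of (2.4).* A *frame* for $V$ is a compact connected set $\Gamma\subset D$, with connected complement, such that each $V_j$ is a component of the interior of $\Gamma$. The disks containing $\Gamma$ form a neighborhood basis of $\Gamma$. By Carathéodory's kernel theorem, $\tau(N)\to0$ as $N\downarrow\Gamma$.

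By (2.3), $[\nu_{D,N}]_V$ has a limit $\nu_\Gamma$ as $N\downarrow\Gamma$, and $\nu_\Gamma$ satisfies the required inequality whenever $N\supset\Gamma$. In particular
$$\Gamma\subset\Gamma'\quad\Longrightarrow\quad\nu_\Gamma=\nu_{\Gamma'}.\tag{2.5}$$

Fix a frame $\Gamma$ obtained by joining $\overline{V_j}$ to $\overline{V_{j+1}}$ by disjoint smooth arcs, and let $N$ be any disk with $\overline V\subset N\subset D$. Choose a closed smooth Jordan domain $Q\subset N$ whose interior contains $\overline V$. Since $D\setminus Q$ is an annulus, there is a compactly supported isotopy $\psi_s$ of $D$, fixing $Q$ pointwise, with $\psi_0=id$ and $\psi_1(\Gamma)\subset N$.

Thicken the arcs of $\Gamma$ slightly, except near their endpoints. This gives a frame $\Gamma^+\supset\Gamma$ whose interior contains $\Gamma\setminus\mathrm{int}\,Q$. All the sets $\psi_s(\Gamma)$ and $\psi_s(\Gamma^+)$ are frames, and $\psi_{s'}(\Gamma)\subset\psi_s(\Gamma^+)$ when $s'$ is near $s$. By (2.5), $\nu_{\psi_s(\Gamma)}$ is locally constant in $s$.

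Thus $\nu_\Gamma=\nu_{\psi_1(\Gamma)}$, and this law satisfies the inequality for $N$. Uniqueness holds because $\tau(N)$ can be arbitrarily small. ∎

*Proof of (2.1).* For regular $V$, property (i) and conformal invariance are clear from (2.4). So is compatibility with omitting components of $V$. Taking $N\subset D'$ in (2.4) gives
$$\nu_{D,V}=\nu_{D',V}*\nu_{D,D'}\qquad(\overline V\subset D'\subset D).\tag{2.6}$$

We next prove that $\nu_{D,V'}=\nu_{V,V'}*\nu_{D,V}$ when $V,V'$ are regular and $\overline{V'}\subset V$. We change one component at a time. So suppose instead that $V'=V_1'\cup V_2\cup V_3\cup\cdots$, where $V_1'$ is regular with closure in $V_1$.

Take a frame $\Gamma$ for $V$, made with arcs. Joining the components of $V_1'$ to these arcs inside $V_1$, we obtain a frame $\Gamma'\subset\Gamma$ for $V'$. Choose disks $N_m\downarrow\Gamma$ and $N_m'\downarrow\Gamma'$, with $N_m'\subset N_m$. Then
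$$[\nu_{D,N_m'}]_{V'}=[\nu_{N_m,N_m'}]_{V'}*\nu_{D,N_m}.\tag{2.7}$$

Consider the first factor on the right. By (2.4) and (2.6), its restriction to $V_1'$ is asymptotic to
$$\nu_{N_m,V_1'}=\nu_{V_1,V_1'}*\nu_{N_m,V_1}.$$
This tends to $\nu_{V_1,V_1'}$, because $\nu_{N_m,V_1}$ tends to Haar measure on $U$, by (1.3). On each of the other components, (2.2) shows that the function is asymptotically a constant in $U$. The operation $[\,\cdot\,]_{V'}$ makes these constants Haar distributed, independent of each other and of the restriction to $V_1'$. Hence the first factor tends to $\nu_{V,V'}$.

The restrictions of the $\nu_{D,N_m}$ to $V$ are tight, and every limit point $\nu$ satisfies $[\nu]_V=\nu_{D,V}$. Since $\nu_{V,V'}$ is right $U^V$-invariant, $\nu_{V,V'}*\nu=\nu_{V,V'}*\nu_{D,V}$. So (2.7) gives the sewing rule in the limit.

Now let $V\subset D$ be any admissible set. Exhaust it by regular sets $V^m$, with $\overline{V^m}\subset V^{m+1}$, having at most one component in each component of $V$. By the sewing rule and (1.3), the $\nu_{D,V^m}$ form a Cauchy sequence for each $d_A$. Define $\nu_{D,V}$ to be the limit. Interlacing shows that it does not depend on the exhaustion. It agrees with the earlier definitions, because $\nu_{V,V^m}$ tends to Haar measure on $U^V$.

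If $V'$ is regular with closure in $V$, then for large $m$
$$\nu_{V,V'}=\nu_{V^m,V'}*\nu_{V,V^m},\qquad\nu_{D,V'}=\nu_{V^m,V'}*\nu_{D,V^m}.$$
The first identity shows that $\nu_{V^m,V'}\to\nu_{V,V'}$. The second then gives $\nu_{D,V'}=\nu_{V,V'}*\nu_{D,V}$. Exhausting a general $V'$ proves (iii).

For uniqueness, note that in any such family $\nu_{D,V}=\nu_{N,V}*\nu_{D,N}$, and the marginal of $\nu_{N,V}$ on $V_j$ is $\nu_{N,V_j}$. By (1.3) this forces the inequality in (2.4). The formula for general $V$ is forced in the same way. ∎

## §3. Correlation Functions and the Random Field.

In this section $D\subset\mathbb C$ is a disk. Let $\varphi_1,\dots,\varphi_n$ be eigenfunctions, with eigenvalues $c_i$. For distinct $z_i\in D$ and $g\in G^n$, define
$$\Psi_D(z;g)=\int\prod_ir_V(z_i)^{2\kappa c_i}\,\varphi_i(\Phi(z_i)g_i)\;d\nu_{D,V}(\Phi),\tag{3.1}$$
where $V\subset D$ is admissible and contains the $z_i$ in distinct components.

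**(3.2) Proposition.** *The integral (3.1) converges and does not depend on $V$. For a conformal map $f$,*
$$\Psi_{f(D)}(f(z);g)=\prod|f'(z_i)|^{2\kappa c_i}\,\Psi_D(z;g).$$
*For the unit disk,*
$$\frac{\partial\Psi_\Delta}{\partial z_i}=-2\kappa\Big(\sum_{j\ne i}\frac{\Omega_{ij}}{z_i-z_j}+\sum_j\frac{\Omega_{ij^*}}{z_i-1/\bar z_j}\Big)\Psi_\Delta,\tag{3.3}$$
*and $\partial\Psi_\Delta/\partial\bar z_i$ is given by the conjugate operator.*

If the invariant form is normalized so that $\langle\vartheta,\vartheta\rangle=2$, the coefficient $-2\kappa$ becomes $1/(-k+\check h)$. Thus (3.3) is the Knizhnik–Zamolodchikov system of level $-k$ on the double of the disk.

*Proof of (3.2).* Each $\Phi(z_i)$ has moments of all orders. By Hölder's inequality the integral converges, and it belongs to $\mathcal F$ as a function of $g$. By (2.1) and (a) of (1.10), it does not change when $V$ is made smaller, and any two choices of $V$ contain a third. The covariance follows from conformal invariance.

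If a disk $D'\subset D$ contains all the $z_i$, sewing gives $\Psi_D=P_{D,D'}\Psi_{D'}$. Apply (b) of (1.10) with $f_s(z)=z+sq(z)$, where $q$ is a polynomial. At $s=0$ we obtain
$$\partial_s\Big(\prod|f_s'(z_i)|^{-2\kappa c_i}\,\Psi_\Delta(f_s(z))\Big)=-\omega(\partial_s)\Psi_\Delta(z).$$
The operators $\Omega_{ii}$ and $\Omega_{i^*i^*}$ act on $\Psi_\Delta$ by $c_i$, so the terms with $I=J$ cancel the derivative of the prefactor. The values $q(z_i)$ are arbitrary, and (3.3) follows. ∎

Let $\pi$ be the irreducible representation with highest weight $\lambda$, and suppose that
$$\beta=4\kappa\langle\lambda,\lambda\rangle<2.$$
For $\Phi\sim\nu_{D,V}$ and $z\in V$ put
$$H^V(z)=r_V(z)^{2\kappa c(\lambda)}\,\pi\big(\Phi(z)^*\Phi(z)\big).$$
A sequence of admissible sets $V^m\subset D$ is *fine* if each $D\setminus V^m$ has area zero, and the largest diameter of a component meeting a given compact subset of $D$ tends to zero. For example, one can remove finer and finer grids from $D$.

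**(3.4) Theorem.** *There is a random Radon measure $H_D$ on $D$, with values in nonnegative Hermitian matrices, such that $H^{V^m}d^2z\to H_D$ in law for every fine sequence. It has the following properties.*

*(a) It is locally square integrable, and $\mathbb E\,H_D=r_D^{2\kappa c(\lambda)}\,\mathrm{Id}\,d^2z$.*

*(b) For a conformal map $f$, $H_{f(D)}$ has the law of $f_*\big(|f'|^{2+2\kappa c(\lambda)}H_D\big)$.*

*(c) Let $V\subset D$ be admissible, with components $V_j$. The restriction of $H_D$ to $V$ has the law of*
$$\sum_j\pi(\Phi)^*\,H_{V_j}\,\pi(\Phi),$$
*where $\Phi\sim\nu_{D,V}$ and the $H_{V_j}$ are all independent.*

*Proof of (3.4).* For $V'\subset V$ we couple $H^V$ and $H^{V'}$ by writing $\Phi'=b\Phi$, with $b\sim\nu_{V,V'}$ independent of $\Phi$. By (a) of (1.10),
$$\mathbb E\big(H^{V'}(z)\mid\Phi\big)=H^V(z).\tag{3.5}$$
Given $\Phi$, the restrictions of $H^{V'}$ to the components of $V$ are independent.

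Let $z,w$ lie in a fixed compact subset of $D$. The largest Casimir eigenvalue on $\pi\otimes\pi$ is $c(2\lambda)=2c(\lambda)+2\langle\lambda,\lambda\rangle$. So (a) of (1.10) also gives
$$\mathbb E\big(\mathrm{tr}\,H^V(z)\big)^2\le C\,r_V(z)^{-\beta}.\tag{3.6}$$
We claim that, uniformly in $V$,
$$m_V(z,w):=\mathbb E\big(\mathrm{tr}\,H^V(z)\;\mathrm{tr}\,H^V(w)\big)\le C|z-w|^{-\beta}.\tag{3.7}$$

Suppose first that $z$ and $w$ lie in different components. Then $m_V$ does not depend on $V$, by (3.2). Take $V$ to be two round disks with radii comparable to $|z-w|$, and use (3.6) and the Cauchy–Schwarz inequality.

Suppose next that they lie in one component, at hyperbolic distance greater than $R$. Cut this component along their perpendicular bisector, obtaining $V'$. As $R\to\infty$, the ratio $r_{V'}/r_V$ tends to $1$ at both points, and $\pi(b^*b)$ tends to $1$ in $L^2$ at both points. We can therefore fix $R$ so that
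$$\mathbb E\big(H^{V'}(z)\otimes H^{V'}(w)\mid\Phi\big)\ge\tfrac12\,H^V(z)\otimes H^V(w).$$
Then $m_V\le2m_{V'}$, and the first case applies.

If the distance is at most $R$, Koebe's theorem gives $|z-w|\le C\min(r_V(z),r_V(w))$, and we use (3.6) again. This proves (3.7).

Now let $V'\subset V$ have full area, and let $\psi\in C_c(D)$. Suppose that the components $V_j$ meeting the support of $\psi$ have diameter at most $\epsilon$. By (3.5) and conditional independence, in the Hilbert–Schmidt norm,
$$\mathbb E\Big\|\int\psi\,(H^{V'}-H^V)\Big\|^2\le\sum_j\mathbb E\Big\|\int_{V_j}\psi H^{V'}\Big\|^2\le C\iint_{|z-w|\le\epsilon}\frac{|\psi(z)\psi(w)|}{|z-w|^\beta}.\tag{3.8}$$
The right side tends to zero with $\epsilon$.

Along a decreasing fine sequence, the martingales $\int\psi H^{V^m}$ therefore converge in $L^2$ and almost surely. By positivity the limits define a random measure $H_D$, which satisfies (a). Any other fine sequence is compared with this one by applying (3.8) to the intersections.

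A conformal map carries fine sequences to fine sequences, which gives (b). For (c), let $V^m$ be fine. Then $V^m\cap V_j$ is fine in $V_j$, and
$$\nu_{D,V^m\cap V}=\nu_{V,V^m\cap V}*\nu_{D,V}.$$
For large $m$, the components of $V^m$ which meet a given compact subset of $V$ are contained in $V$. Letting $m\to\infty$ proves (c). ∎

By (a), $H_D$ almost surely gives no mass to a given set of area zero. So if $V$ is obtained by cutting $D$ along curves, (c) describes the whole field.

## §4. The Sphere and the Diagonal Distribution.

From now on $0<\kappa\le1$. We let $G$ act on $\mathrm{Hol}(V)$ by right multiplication by a single constant.

**(4.1) Theorem.** *There are probability measures $\nu_{\hat{\mathbb C},V}$ on $\mathrm{Hol}(V)/G$, indexed by the admissible sets $V$, which are Möbius invariant and satisfy*
$$\nu_{\hat{\mathbb C},V'}=\nu_{V,V'}*\nu_{\hat{\mathbb C},V}.$$
*For bounded $V\subset\mathbb C$, $\nu_{\hat{\mathbb C},V}$ is the limit of $\nu_{R\Delta,V}$ modulo $G$, as $R\to\infty$.*

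*Proof of (4.1).* On a disk, the function $\theta(\Phi)=\Phi'\Phi^{-1}$ determines $\Phi$ modulo $G$. Let $b_j\sim\nu_{e^j\Delta,e^{j-1}\Delta}$ be independent. Then $B_m=b_1\cdots b_m$ has law $\nu_{e^m\Delta,\Delta}$, and
$$\theta(B_m)=\sum_{j=1}^mAd(B_{j-1})\,\theta(b_j).\tag{4.2}$$
By scaling, $\mathbb E\|\theta(b_j)(z)\|\le Ce^{-j}$, locally uniformly for $z\in\Delta$.

If $e$ is a unit highest root vector, then $\|Ad(g)e\|=\mathbf a(g)^\vartheta$. This is an eigenfunction with eigenvalue $c(\vartheta/2)=\frac12-\frac1{4\check h}$. The $U$-translates of $e$ span $\mathfrak g$, so (a) of (1.10) gives
$$\mathbb E\,\|Ad\,B_j(z)\|\le C\exp\Big(\kappa j\big(1-\tfrac1{2\check h}\big)\Big).\tag{4.3}$$
Hence (4.2) converges in $L^1$, locally uniformly in $z$ and uniformly in $\kappa\le1$. The same estimate applies to a last, incomplete factor. So $\nu_{R\Delta,\Delta}$ has a limit modulo $G$, and the limit depends continuously on $\kappa$.

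Let $D(p,\epsilon)$ be the complement of the closed spherical disk with center $p$ and radius $\epsilon$. By rotation, scaling and sewing, $\nu_{D(p,\epsilon),V}$ has a limit modulo $G$ as $\epsilon\to0$, whenever $p\notin\overline V$. This limit is continuous in $\kappa$. We must show that it does not depend on $p$.

Suppose that $\kappa<1$ and that $V=D'$ is a Jordan domain. Let $p$ move along a smooth path outside $\overline{D'}$, and write $P=P_{D(p,\epsilon),D'}$. Let $F\in\mathcal F$ be a compactly supported smooth function of the $g_ig_1^{-1}$. We compute the derivative of $PF(1)$ by (b) of (1.10).

The function $PF$ is invariant under simultaneous right translation by $G$. At $g=1$, the operator $\Omega_{IJ}$ coincides with the operator built in the same way from right translations. Therefore
$$\sum_j\Omega_{ij}PF(1)=0=\sum_j\Omega_{i^*j^*}PF(1).$$
The Riemann maps are now Möbius transformations, so $d\ell_{ij}=\frac12(d\ell_{ii}+d\ell_{jj})$. Thus only the mixed terms of $\omega$ contribute.

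We can take the Riemann maps to be $O(\epsilon)$ on $D'$, together with their derivatives along the path. Then $d\ell_{ij^*}=O(\epsilon^2)$. On the other hand, (a) of (1.10) for the adjoint representation gives
$$|\Omega_{ij^*}PF(1)|\le C\,\mathbb E\big(\|Ad\,\Phi(z_i)\|\,\|Ad\,\Phi(z_j)\|\big)\le C\epsilon^{-2\kappa}.\tag{4.4}$$
So $PF(1)$ varies by $O(\epsilon^{2-2\kappa})$ along the path. Hence the limit is the same for all families of round disks whose complements shrink to a point outside $\overline{D'}$.

If $V$ is regular and $p,p'\notin\overline V$, there is a Jordan domain $D'\supset\overline V$ whose closure omits $p$ and $p'$. By sewing, the same conclusion holds for $V$. The limit $\nu_{\hat{\mathbb C},V}$ is therefore well defined and Möbius invariant. Both assertions extend to $\kappa=1$ by continuity, and the sewing rule passes to the limit.

General admissible sets are treated by exhaustion, as in the proof of (2.1). That argument applies modulo $G$, because $d$ is right invariant. ∎

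If $V\subset\hat{\mathbb C}$ has full area, the formula in (c) of (3.4), with $\Phi\sim\nu_{\hat{\mathbb C},V}$, defines the field on the sphere modulo $G$. Its law does not depend on $V$, since any two such sets contain a third.

We now turn to the analogue of (0.1). When $\infty\in V$, we normalize $\Phi\in\mathrm{Hol}(V)/G$ by $\Phi(\infty)=1$.

**(4.5) Theorem.** *(a) Let $\lambda_1,\dots,\lambda_n\in\mathfrak h_{\mathbb R}^*$ have sum zero. There is a constant $Z=Z(\kappa;\lambda_1,\dots,\lambda_n)$ such that, whenever $\infty,z_1,\dots,z_n$ lie in distinct components of $V$,*
$$\int\prod_j\mathbf a(\Phi(z_j))^{-i\lambda_j}\,d\nu_{\hat{\mathbb C},V}=Z\prod_jr_V(z_j)^{\frac\kappa2\langle\lambda_j,\lambda_j+4i\delta\rangle}\prod_{j<l}|z_j-z_l|^{\kappa\langle\lambda_j,\lambda_l\rangle}.\tag{4.6}$$

*(b) Let $\psi\in C_c(\mathbb C,\mathfrak h_{\mathbb R}^*)$ have integral zero. Let $V$ consist of a fixed disk about $\infty$, far from the support of $\psi$, and the open squares $Q_j$ of the grid of mesh $\epsilon$ which meet this support. Let $z_j$ be the center of $Q_j$, and put $\lambda_j=\int_{Q_j}\psi$. As $\epsilon\to0$,*
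$$\sum_j\lambda_j\big(\log\mathbf a(\Phi(z_j))\big)$$
*converges in law to a centered Gaussian variable with variance*
$$-\kappa\iint\langle\psi(z),\psi(w)\rangle\log|z-w|\;d^2z\,d^2w.$$

Part (b) says that $\log\mathbf a$ is the whole plane Gaussian free field with values in $\mathfrak h_{\mathbb R}$, modulo constants. This agrees with the formal calculation in [GK].

*Proof of (4.5).* By continuity we may suppose in (a) that $\kappa<1$. Put $\Lambda_j=-i\lambda_j/2$ for $j\ge1$, and $\Lambda_0=-2\delta$. We first place $\Lambda_0$ at a finite point $z_0$. Define
$$F(g_0,\dots,g_n)=\int_U\prod_{j=0}^n\mathbf a(g_ju)^{2\Lambda_j}\,du.$$
Since $\sum2\Lambda_j=-4\delta$, the integrand is a density on the flag manifold. So $F$ is invariant under simultaneous right translation by $G$. Moreover
$$|F|\le\int_U\mathbf a(g_0u)^{-4\delta}du=1.$$
The derivatives $XF$ are bounded in the same way, since $X\mathbf a^{2\Lambda}/\mathbf a^{2\Lambda}$ is a smooth function on the flag manifold.

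For a regular set $V$ separating the points, put
$$\Psi_R(z)=\prod_jr_V(z_j)^{2\kappa c(\Lambda_j)}\int F\big(\Phi(z_0),\dots,\Phi(z_n)\big)\,d\nu_{R\Delta,V}.$$
By right $U$-invariance, this is the value at $g=1$ of (3.1), with $D=R\Delta$ and $\varphi_j=\mathbf a^{2\Lambda_j}$.

We apply (3.3), scaled to $R\Delta$, at $g=1$. As before, the $\Omega_{IJ}$ can be computed there using right translations. For the holomorphic and the antiholomorphic right actions, $\mathbf a^{2\Lambda}$ is a highest weight vector of weight $\Lambda$. Hence, for $j\ne l$, both $\Omega_{jl}$ and $\Omega_{j^*l^*}$ act by $\langle\Lambda_j,\Lambda_l\rangle$.

The mixed operators commute with the average over $U$. They therefore contribute $O(R^{2\kappa})$, as in (4.4), and their coefficients are $O(R^{-2})$. These bounds are locally uniform in $z$. Letting $R\to\infty$, and using the connectedness of the configuration space, we obtain
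$$\Psi_\infty(z)=Z\prod_{0\le j<l\le n}|z_j-z_l|^{-4\kappa\langle\Lambda_j,\Lambda_l\rangle}.\tag{4.7}$$

By sewing and (a) of (1.10), $\Psi_\infty$ can be computed with any admissible $V$ which separates the points. Also
$$F(g)=\int_U\prod_{j\ge1}\mathbf a(g_jg_0^{-1}u)^{2\Lambda_j}\,du,$$
and the average over $u$ can be dropped, by the left $U^V$-invariance of the measure. Finally, $c(\Lambda_0)=0$ and $\sum_{l\ne j}\langle\Lambda_j,\Lambda_l\rangle=-c(\Lambda_j)$. So the Möbius transformation $z\mapsto1/(z-z_0)$ converts (4.7) into (4.6).

In (b), the radii $r_V(z_j)$ are equal, $\sum\lambda_j=0$, and $\sum|\lambda_j|^2=O(\epsilon^2)$. Hence the first product on the right of (4.6) tends to $1$. The second tends to the required Gaussian characteristic function. It remains to show that $Z\to1$.

The constant $Z$ does not change if we place $\lambda_j$ at $z_{\sigma(j)}$, for a permutation $\sigma$. Let $\sigma$ be uniformly distributed. Since $\sum\lambda_j=0$, for any $x_j\in\mathfrak h_{\mathbb R}$ we have
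$$\mathbb E_\sigma\Big|\sum_j\lambda_j(x_{\sigma(j)})\Big|^2\le\frac C{n-1}\sum|\lambda_j|^2\sum|x_j|^2\le C\epsilon^4\sum|x_j|^2.\tag{4.8}$$

Take first $x_j=\log\mathbf a(\Phi(z_j))$. Sew through a fixed round disk containing the support of $\psi$. This writes $\Phi(z_j)$ as $b(z_j)$ times a factor which is bounded in probability, uniformly in $j$ and $\epsilon$. By (a) of (1.10), $\mathbb E\|b(z_j)\|^2\le C\epsilon^{-C}$. It follows that $\sum|x_j|^2=O(\epsilon^{-2}\log^2\epsilon)$ in probability, so the right side of (4.8) tends to zero in probability. It also tends to zero when $x_j=\chi(z_j)$, for a fixed continuous function $\chi$.

We can therefore choose deterministic permutations $\sigma_\epsilon$ such that $\sum\lambda_j(\log\mathbf a(\Phi(z_{\sigma_\epsilon(j)})))\to0$ in probability, and such that the measure with mass $\lambda_j$ at $z_{\sigma_\epsilon(j)}$ tends weakly to zero. For these configurations the left side of (4.6) tends to $1$. The second product on the right also tends to $1$: pairs at distance less than $\eta$ contribute $O(\eta^2|\log\eta|)$ to its logarithm, and weak convergence takes care of the others. Thus $Z\to1$. ∎

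**Remark (4.9).** We have not evaluated $Z$ for fixed $n$. The analogy with (0.1) suggests that
$$Z=\prod_j\prod_{\alpha>0}\frac{\Gamma(1+\kappa\langle2\delta-i\lambda_j,\alpha\rangle)}{\Gamma(1+\kappa\langle2\delta,\alpha\rangle)}.$$
This is a conjecture, and it is not used anywhere in the paper.

## Appendix. The Invariant Measure for the Loop Group.

Let $L_{pol}U$ be the group of loops in $U$ with finite Fourier series, and let
$$\mathbf LG=G(\mathbb C((z^{-1})))\times_{G(\mathbb C[z,z^{-1}])}G(\mathbb C((z)))$$
be the formal completion. We use two results from [Pi2] (see also §3 of [Pi3]). First, $\mathbf LG$ carries an $L_{pol}U$-biinvariant probability measure. Second, any such measure $\mu$ is carried by the open top stratum, where there is a unique factorization $g=g_-g_0g_+$. Here $g_0\in G$, and $g_\pm$ are formal power series in $z^{\pm1}$ with constant term $1$.

**(A.1) Theorem.** *Let $\kappa=1$. If $g$ has law $\mu$, then $\Phi(z)=g_-(1/z)$, taken modulo $G$, has law $\nu_{\hat{\mathbb C},\Delta}$.*

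We will show that the law of $\Phi$ is stationary for (1.2) along concentric circles.

Left multiplication by $v(1/z)$, with $v\in L_{pol}U$, replaces $\Phi$ by $\Phi_1$, where $v\Phi=\Phi_1y$ with $\Phi_1\in G(\mathbb C[[z]])$ and $y\in G(\mathbb C[z^{-1}])$. Accordingly, for $j\in\mathbb Z$, define holomorphic vector fields on $G(\mathbb C[[z]])$ by
$$J^j_a\Phi=\Phi\cdot\big(z^jAd(\Phi^{-1})t_a\big)_{\ge0},\qquad\mathcal D\Phi=z\Phi'.$$
For $j\ge0$ we have $J^j_a\Phi=z^jt_a\Phi$. The complex span of the vector fields generated by $L_{pol}\mathfrak u$ is the span of the $J^{-j}_a-\overline{J^j_a}$.

A *test function* is a compactly supported smooth function of the first $m$ Taylor coefficients of $\theta(\Phi)$, for some $m$. If $F$ is a test function and $j\ge0$, then so is $J^j_aF$, and it vanishes for $j>m$.

**(A.2) Lemma.** *If $F$ is a test function, then $(J^{-j}_a-\overline{J^j_a})F$ is $\mu$-integrable, and its integral is zero.*

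*Proof of (A.2).* Let $e$ be a root vector for some maximal torus of $U$, scaled so that $e,[e,e^*],e^*$ is a standard triple. The loops $\xi=ez^{-j}-e^*z^j$ span $L_{pol}\mathfrak u$, and $v_s=\exp(s\xi)\in L_{pol}U$ is a trigonometric polynomial in $s$.

For almost every $\Phi$, the factorization $v_s\Phi=\Phi_sy_s$, with $y_s(\infty)=1$, exists for almost every $s$. The matrix $y_s^{-1}$ is the unique polynomial in $z^{-1}$ with constant term $1$ for which $v_s\Phi y_s^{-1}$ has no pole. Its degree is at most the order of the pole of $v_s^{-1}$.

By Cramer's rule, each Taylor coefficient of $\theta(\Phi_s)$ is a rational function of $e^{is}$, of degree bounded independently of $\Phi$. Hence $s\mapsto F(\Phi_s)$ extends to a smooth periodic function, which vanishes near the poles. Its total variation is bounded independently of $\Phi$. Integrate its derivative over $s$ and $\Phi$, and use Fubini's theorem and the invariance of $\mu$. ∎

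The next identity is a form of the Sugawara construction.

**(A.3) Lemma.** *On test functions,*
$$\sum_a\Big(J^0_aJ^0_a+2\sum_{j\ge1}J^{-j}_aJ^j_a\Big)=\mathcal D.$$

*Proof of (A.3).* Let $\mathcal S$ denote the left side, and let $\mathcal C$ be the holomorphic Casimir operator for right multiplication by constants. Since $\mathcal C$ kills test functions, it suffices to show that $\mathcal S-\mathcal C=\mathcal D$ on all smooth functions of finitely many coefficients of $\Phi$.

Write $\langle\cdot,\cdot\rangle_0$ for the constant term of the Killing form. A holomorphic covector at $\Phi$ has the form $\Phi\eta\mapsto\langle\psi,\eta\rangle_0$, with $\psi\in\mathfrak g[z^{-1}]$. Its value on $J^j_a$ is $\langle Ad(\Phi)\psi,z^jt_a\rangle_0$. The principal symbol of $\mathcal S$ is therefore
$$\langle Ad(\Phi)\psi,Ad(\Phi)\psi\rangle_0=\langle\psi(\infty),\psi(\infty)\rangle,$$
which is the symbol of $\mathcal C$. So $\mathcal S-\mathcal C$ is a holomorphic vector field, and we can identify it by applying it to the matrix $\Phi$.

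For a power series $A$ we have $\sum_{j\ge1}z^j(z^{-j}A)_{\ge0}=zA'$. The terms with $j=0$ cancel $\mathcal C\Phi$. With $\theta=\theta(\Phi)$, it follows that
$$(\mathcal S-\mathcal C)\Phi=2z\sum_at_a\Phi\,(\Phi^{-1}t_a\Phi)'=2z\sum_at_a[t_a,\theta]\,\Phi=z\sum_a[t_a,[t_a,\theta]]\,\Phi.$$
In the last step we used the fact that $\sum t_a^2$ commutes with $\theta$. For the Killing form, $\sum_a[t_a,[t_a,\theta]]=\theta$. Thus $(\mathcal S-\mathcal C)\Phi=z\Phi'$. ∎

*Proof of (A.1).* Consider (1.2) for the chain $e^{-t}\Delta$, and put $b_t(z)=\Phi_t(e^{-t}z)$. Then $\theta(b_t)$ has the same law as $\theta$ under $\nu_{e^t\Delta,\Delta}$. For an independent initial value $\Phi$, define
$$\theta_t=\theta\big(b_t(z)\,\Phi(e^{-t}z)\big)=\theta(b_t)+e^{-t}Ad(b_t)\,\theta(\Phi)(e^{-t}z).\tag{A.4}$$

The first $m$ coefficients of $\theta_t$ form a nonexploding diffusion with smooth coefficients. For this chain $\rho_t$ is uniform, and $S(z,\zeta)=1+2\sum_{j\ge1}(z/\zeta)^j$. So for $\kappa=1$ the generator is
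$$\mathcal A=\sum_a\Big(\tfrac12\big(J^0_a+\overline{J^0_a}\big)^2+4\sum_{j\ge1}\overline{J^j_a}J^j_a\Big)-\mathcal D-\overline{\mathcal D}.$$
By (A.3), on test functions,
$$\mathcal A=\tfrac12\sum_a\big(J^0_a-\overline{J^0_a}\big)^2-\mathcal B-\overline{\mathcal B},$$
where
$$\mathcal B=\sum_a\Big(\big(J^0_a-\overline{J^0_a}\big)J^0_a+2\sum_{j\ge1}\big(J^{-j}_a-\overline{J^j_a}\big)J^j_a\Big).$$
Hence (A.2) gives $\int\mathcal AF\,d\mu=0$ for every test function $F$.

By Echeverría's theorem (Theorem 4.9.17 of [EK]), a probability measure with this property is the marginal of a stationary solution of the martingale problem for $\mathcal A$. That problem is well posed, since the coefficients are smooth and there is no explosion. So if $\Phi$ comes from $\mu$, the law of $\theta_t$ does not depend on $t$.

Let $t\to\infty$ through the integers. By (4.3) and Cauchy's estimates, each coefficient of the last term in (A.4) tends to zero in probability. By (4.1), the law of $\theta(b_t)$ tends to that of $\theta$ under $\nu_{\hat{\mathbb C},\Delta}$. This proves (A.1), and completes the proof of (0.3). ∎

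## References

[ABI] A Alekseev, A Bytsko and K Izyurov, On SLE martingales in boundary WZW models, Lett Math Phys 97 (2011) 243–261.

[B] G Baverez, Unitarising measures for Kac–Moody algebras, arXiv:2602.06094.

[BGLW] E Bettelheim, I Gruzberg, A Ludwig and P Wiegmann, Stochastic Loewner evolution for conformal field theories with Lie group symmetries, Phys Rev Lett 95 (2005) 251601.

[D] J Dubédat, Commutation relations for Schramm–Loewner evolutions, Comm Pure Appl Math 60 (2007) 1792–1847.

[EK] S Ethier and T Kurtz, Markov Processes: Characterization and Convergence, Wiley (1986).

[GK] K Gawędzki and A Kupiainen, Coset construction from functional integrals, Nucl Phys B 320 (1989) 625–668.

[GKR] C Guillarmou, A Kupiainen and R Rhodes, Probabilistic construction of the $\mathbb H^3$-Wess–Zumino–Witten conformal field theory and correspondence with Liouville theory, preprint (2025).

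[HN] H Hedenmalm and P Nieminen, The Gaussian free field and Hadamard's variational formula, Probab Theory Related Fields 159 (2014) 61–73.

[Kah] J-P Kahane, Sur le chaos multiplicatif, Ann Sci Math Québec 9 (1985) 105–150.

[Kas] C Kassel, Quantum Groups, Springer-Verlag (1995).

[KN] D Karabali and V P Nair, A gauge-invariant Hamiltonian analysis for non-abelian gauge theories in (2+1) dimensions, Nucl Phys B 464 (1996) 135–152.

[KZ] V Knizhnik and A Zamolodchikov, Current algebra and Wess–Zumino model in two dimensions, Nucl Phys B 247 (1984) 83–103.

[Pi1] D Pickrell, The diagonal distribution for the invariant measure of a unitary type symmetric space, arXiv:math/0506283.

[Pi2] D Pickrell, Invariant measures for unitary forms of Kac–Moody Lie groups, Memoirs of the AMS, Vol 146, No 693 (2000).

[Pi3] D Pickrell, An invariant measure for the loop space of a simply connected compact symmetric space, arXiv:math-ph/0409013.

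[Pi4] D Pickrell, Notes on invariant measures for loop groups, arXiv:2207.09913.

[Po] Ch Pommerenke, Univalent Functions, Vandenhoeck and Ruprecht (1975).
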